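\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Planar spanning trees]{Asymptotic evolution of planar uniform spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

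\begin{abstract}
A swap in a spanning tree deletes one edge and joins the two resulting pieces by another. We study the Markov chain of random swaps on the wired uniform spanning tree of a planar domain with lattice mesh $\delta$. When each edge is deleted at rate of order $\delta^{5/4}$, the stationary chain converges as $\delta\to0$ to a reversible, conformally covariant Markov process of real trees embedded in the domain. In the limit, a subtree is pruned at a point chosen according to natural length, and is re-attached at a point chosen according to natural length on the curve that surrounds it. We identify the Dirichlet form of this process and prove that the process is mixing. As a consequence, the planar uniform spanning tree is noise sensitive with sharp threshold $\delta^{5/4}$: its large-scale geometry survives the resampling of a much smaller fraction of the edges, and is completely renewed by the resampling of a much larger fraction.
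\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a spanning tree of a finite connected graph with a distinguished vertex, the root. Deleting an edge $g$ of $T$ separates a set $S(T,g)$ of vertices from the root. Write $C(T,g)$ for the set of edges of the graph with exactly one endpoint in $S(T,g)$. For each $h\in C(T,g)$, the edge set $T-g+h$ is again a spanning tree. Given positive edge lengths $\ell(e)$, the \emph{swap chain} moves from $T$ to $T-g+h$ at rate
\begin{equation}\label{rates}
\frac{\ell(g)\,\ell(h)}{\ell(C(T,g))},\qquad g\in T,\ h\in C(T,g),
\end{equation}
where the length of a set of edges is the sum of their lengths. Thus $g$ is deleted at rate $\ell(g)$ and its replacement is chosen in proportion to length. The rates are symmetric, so the uniform distribution is reversible. For constant $\ell$ this is the usual basis exchange walk.

Evans and Lidman \cite{EL} considered a version of this chain on the complete graph, in which the new edge starts at the same vertex as the old one. Rooted spanning trees are then the same thing as acyclic mappings. Following the treatment of subtree prune and regraft moves by Evans and Winter \cite{EW}, they used a Dirichlet form to build a process of real trees ($\R$-trees) that should be the scaling limit. Neither paper proves convergence, and neither determines whether the process forgets its initial state. These are the basic questions about any continuum dynamics of random trees. We answer both for the uniform spanning tree of the plane, where the geometry is not of mean-field type and where, to our knowledge, no limit process had been constructed.

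Consider the square lattice of mesh $\delta$ in a domain $D$, with the boundary vertices identified to form the root. The tree has order $\delta^{-2}$ edges, and a macroscopic branch has order $\delta^{-5/4}$ edges. This suggests taking $\ell$ of order $\delta^{5/4}$, so that a given branch is cut at a rate of order one. The set $C(T,g)$ corresponds to a cycle in the dual lattice, which lies in the dual tree apart from one edge. One therefore expects that, in the limit, subtrees are pruned according to the length measure of the tree and re-attached according to the length measure of the dual tree. Our results are the following.
\begin{itemize}
\item The stationary swap chain converges in Skorokhod space, for a spatial Gromov--Hausdorff metric, to a reversible and conformally covariant Markov process with exactly these dynamics (Theorem~\ref{T:limit}).
\item The limit process is mixing. The discrete trees at times $0$ and $t_\delta$ become identical in the limit if $t_\delta\to0$, and independent if $t_\delta\to\infty$ (Theorem~\ref{T:mixing}). So order $\delta^{-3/4}$ swaps are needed to change the large-scale geometry, and any number of larger order renews it.
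\end{itemize}

There are two difficulties. The first is that the limit makes infinitely many swaps in every time interval, and small swaps alter the cycles on which large ones choose their new edges. Section~\ref{S:compare} gives an inequality, valid on every finite graph, for the effect of suppressing the small swaps. The error is controlled by the length of the subtree spanned by an $\eps$-grid times the largest distance to that subtree. In the plane this product is roughly $\eps^{-3/4}\eps^{5/4}$, which is small.

The second difficulty is that almost all edges are still in place long after the macroscopic picture has changed. We must show that they carry no information about that picture. Conditioning on them amounts to contracting them, and this produces a highly degenerate random network. Section~\ref{S:walk} proves an invariance principle for the network. The key step is that biasing the law of the tree by a suitable electrical quantity changes at most two edges, whereas two edges have almost no effect on a planar random walk.

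The corresponding theorems for critical percolation are due to Garban, Pete and Schramm \cite{GPS1,GPS2}, and the notion of noise sensitivity comes from \cite{BKS}. Those works rely on the independence of the underlying bits, which is not available here. The closest work on spanning trees is that of Benoist, Dumaz and Werner \cite{BDW}. They construct the scaling limit of a uniform spanning tree with Poissonian cuts, and show that the time reversal of the cutting is a Markov process that glues pieces along the dual length measure. In that model the number of pieces changes monotonically, and the question of memory is not addressed. We use their static convergence theorem, which rests on \cite{Sch,LSW,LV}; see also \cite{HS}. The Poisson kernel martingale of Section~\ref{S:mixing} comes from \cite{LSW}. The principle that an invariance principle on a planar graph forces convergence of Poisson kernels is due to Yadin and Yehudayoff \cite{YY}, and we prove the version that we need. Noise sensitivity of the minimum spanning tree of the complete graph is studied in \cite{IP}.

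Our chains start in equilibrium, and we make no claim about arbitrary initial trees. The proofs do not apply to the complete graph, where the product mentioned above is not small.

\section{Spatial $\R$-trees and uniform spanning trees}\label{S:trees}

Fix a domain $D\subset\R^2$ bounded by an analytic Jordan curve, and a continuous function $a:\overline D\to(0,\infty)$. The function $a$ is needed only to express conformal covariance. Let $\hat D$ be the sphere obtained from $\overline D$ by collapsing $\partial D$ to a point, with the quotient metric $\hat d$. Constants denoted by $c$ and $C$ do not depend on $\delta$, which is always small.

\begin{definition}
A \emph{spatial tree} is a compact $\R$-tree $(T,d)$ with a root $\rho$ and a continuous map $\phi:T\to\hat D$ that sends $\rho$ to the collapsed point. The distance between two spatial trees is the infimum of
\[
\sup_{(x,x'),(y,y')\in\mathcal R}|d(x,y)-d'(x',y')|+\sup_{(x,x')\in\mathcal R}\hat d(\phi(x),\phi'(x'))
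\]
over correspondences $\mathcal R$ containing $(\rho,\rho')$. Write $\TT$ for the resulting separable metric space of equivalence classes; compare \cite[Section 3]{BCK}. The \emph{skeleton} of $T$ is the union of its open segments, and $\lambda_T$ is the length measure on the skeleton. The \emph{branch} of $x$ is the segment $[\rho,x]$.
\end{definition}

Let $V\subset\delta\Z^2$ be the set of interior vertices of the lattice approximation of $D$ used in \cite{BDW}. Both $V$ and its complement are connected. Let $\partial V$ be the set of neighbours of $V$ outside $V$, and $E$ the set of edges with an endpoint in $V$. Identify $\partial V$ to a single root, and let $T^\delta$ be the uniform spanning tree of the resulting graph. Give an edge $e$ with midpoint $x_e$ the length
\[
\ell(e):=c_*\,\delta^{5/4}a(x_e),
\]
where $c_*$ is the constant of \cite{LV} that converts numbers of edges to $5/4$-dimensional Minkowski content. With these lengths and its natural embedding, adjusted by $O(\delta)$ at the root, every spanning tree is an element of $\TT$.

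We identify edges with their duals, so that $E\setminus T^\delta$ is the dual tree. Points of $D$ are replaced by the nearest vertex or face when necessary. Put $Z_k:=D\cap2^{-k}\Z^2$. Let $\tau_k$ be the subtree spanned by $Z_k$ and the root, and let $\tau_k^*$ be the subtree of the dual tree spanned by $Z_k$. Finally, let $\cU$ be the uniform spanning tree of the whole lattice $\delta\Z^2$. The following facts are known.

\begin{proposition}\label{P:known}
\begin{itemize}
\item[(i)] \cite{LSW,LV}, \cite[Appendix and Corollary 16]{BDW}. The subtree of $T^\delta$ spanned by the root and finitely many given points converges in law, jointly with the dual subtree spanned by these points, with all paths parametrized by length. The limits are embedded finite trees, and their length is $a$ times Minkowski content. Given the limit subtree $\tau$ spanned by some of the points, the additional arc leading to a further point $z$ is a radial $\mathrm{SLE}_2$ in $D\setminus\tau$, started from harmonic measure. The law of the unparametrized limit is conformally invariant.
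\item[(ii)] \cite[Sections 10 and 11]{Sch}. The limiting dual subtrees avoid $\partial D$ and, apart from their leaves, avoid the limiting primal subtrees. They are determined by the family of all primal subtrees through a topological construction. The largest diameter of a path of the dual tree with no edge in $\tau_j^*$ tends to $0$ in probability as $\delta\to0$ and then $j\to\infty$. For fixed $z\in D$, the diameter of the smallest subtree of $T^\delta$ containing all vertices within distance $\eps$ of $z$ tends to $0$ in probability as $\delta\to0$ and then $\eps\to0$.
\item[(iii)] \cite[Proposition 2.8]{BCK}. For $r\ge\delta$ and $\lambda\ge1$, the probability that $\cU$ contains a path with more than $\lambda(r/\delta)^{5/4}$ edges inside a given disc of radius $r$ is at most $C\exp(-c\lambda^c)$.
\item[(iv)] \cite{FM}, \cite[Chapters 4 and 10]{LP}. Increasing functions of $T^\delta$ that depend on disjoint sets of edges are negatively correlated. There is a coupling in which $T^\delta\subset\cU$.
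\end{itemize}
\end{proposition}

Put $L_k:=\ell(\tau_k)$. Among the paths in the tree that join a vertex to $\tau_k$ and stop on reaching it, let $H_k$ be the largest length and $\Delta_k$ the largest Euclidean diameter.

\begin{lemma}\label{L:twigs}
There are random variables $W$, with every moment bounded uniformly in $\delta$, such that for all $k\ge0$,
\[
\Delta_k\le W2^{-0.9k},\qquad H_k\le W2^{-1.08k},\qquad L_k\le W2^{0.92k}.
\]
\end{lemma}

\begin{proof}
Let $R_j$ be the largest diameter of the path from a point of $Z_{j+1}$ to $\tau_j$. By Wilson's algorithm, given $\tau_j$, each such path is the loop-erasure of a random walk stopped on $\tau_j$. Every vertex is within distance $C2^{-j}$ of $\tau_j\cup(\delta\Z^2\setminus V)$, and this set is connected and unbounded. So the walk has probability at least $c$ of being stopped each time it moves a further distance $C2^{-j}$. Hence $\PP\{R_j>\lambda2^{-j}\}\le C4^je^{-c\lambda}$, and $\sup_j2^{0.9j}R_j$ has bounded moments. The first bound follows from $\Delta_k\le\sum_{j\ge k}R_j$.

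Apply Proposition~\ref{P:known}(iii) to $O(r^{-2})$ discs for each dyadic $r$. This gives a random variable $M$ with bounded moments such that every path of $\cU$ that meets $D$ and has diameter $r\le1+\operatorname{diam}D$ satisfies
\begin{equation}\label{holder}
\delta^{5/4}\times(\text{number of edges})\le Mr^{6/5}.
\end{equation}
Since $T^\delta\subset\cU$, we get $H_k\le CM\Delta_k^{6/5}$ and $L_0\le CM$. The last bound follows from $L_{j+1}-L_j\le|Z_{j+1}|H_j$.
\end{proof}

Lemma~\ref{L:twigs} and Proposition~\ref{P:known}(i) show that $T^\delta$ converges in law in $\TT$. The limit $T$ is the completion of the increasing union of the limits of the $\tau_k$. We write $\bP$ for its law. The union contains the skeleton, and $\phi$ is injective on it. By Proposition~\ref{P:known}(ii) and \eqref{holder}, each fixed $z\in D$ almost surely has a unique preimage in $T$. Therefore the subtree spanned by finitely many fixed points is a function of $T$, and it converges along any sequence of trees that converges to $T$. We keep the notation $\tau_k$, $\tau_k^*$ and $L_k$ for the limit objects.

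\begin{lemma}\label{L:dual}
Let $D'\subset D$ be compact.
\begin{itemize}
\item[(i)] In the coupling $T^\delta\subset\cU$, an edge of $E$ at distance $r$ from $\partial D$ belongs to $\cU\setminus T^\delta$ with probability at most $C\delta^2/r^2$.
\item[(ii)] The maximum of $\ell(C(T^\delta,g)\setminus\tau_j^*)$ over the edges $g\in T^\delta$ in $D'$ tends to $0$ in probability as $\delta\to0$ and then $j\to\infty$. In particular, the maximum of $\ell(C(T^\delta,g))$ over these edges is tight.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Kirchhoff's theorem, the probability is a difference of two effective resistances. Up to a constant factor it is the mixed difference, along the edge, of the function $(x,y)\mapsto\EE_x A(Y-y)$. Here $A$ is the potential kernel of the lattice and $Y$ is the exit point from $V$ of simple random walk. The difference in $y$ is a harmonic function of $x$ bounded by $C\delta/r$. The difference estimate for harmonic functions gives a second factor $C\delta/r$.

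(ii) The set $C(T^\delta,g)-g$ is the path of the dual tree between the two faces next to $g$. Its part outside $\tau_j^*$ consists of at most two paths, each starting next to $g$. These have small diameter by Proposition~\ref{P:known}(ii). By (i), the number $N$ of edges of $\cU\setminus T^\delta$ in a compact neighbourhood of $D'$ has bounded mean. Removing these edges breaks each of the two paths into at most $N+1$ paths of the dual of $\cU$. That dual is itself a uniform spanning tree of a square lattice, so \eqref{holder} applies to it. Tightness follows because $\ell(\tau_j^*)$ converges in law.
\end{proof}

\section{A comparison between two chains on a finite graph}\label{S:compare}

In this section the rooted graph and the lengths are arbitrary. Fix a set $Z$ of vertices. For a spanning tree $T$, let $\tau(T)$ be the subtree spanned by $Z$ and the root, let $L(T)$ be its length, and let $H(T)$ be the largest distance in $T$ from a vertex to $\tau(T)$.

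\begin{definition}
A swap that deletes $g$ is \emph{major} if $S(T,g)$ meets $Z$, that is, if $g\in\tau(T)$. Otherwise it is \emph{minor}. The \emph{truncated chain} makes only the major swaps, at the rates \eqref{rates}.
\end{definition}

A swap and its reverse have the same type, so the truncated chain is also reversible for the uniform distribution $\pi$. Minor swaps do not change $\tau$.

\begin{proposition}\label{P:compare}
Let $X$ be the swap chain and $X'$ the truncated chain, both started from $\pi$. The total variation distance between the laws of $(\tau(X_s))_{s\le t}$ and $(\tau(X'_s))_{s\le t}$ is at most $2t^2\,\pi(LH)$.
\end{proposition}

\begin{proof}
Consider triples $(T,e,e')$ with $e\in T\setminus\tau(T)$ and $e'\in K:=C(T,e)$. Put $T':=T-e+e'$, and give the triple the weight
\[
J(T,e,e'):=\pi(T)\,\ell(e)\ell(e')/\ell(K).
\]
We couple truncated chains started from $T$ and $T'$.

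Let $g\in\tau(T)=\tau(T')$, and put $C:=C(T,g)$ and $C':=C(T',g)$. Each of $S(T,g)$ and $S(T',g)$ either contains $S(T,e)$ or is disjoint from it, and the two sets agree outside $S(T,e)$. Hence $C\setminus K=C'\setminus K$. For each $h$ in this common set, let both trees make the swap $(g,h)$ at rate
\[
\frac{\ell(g)\ell(h)}{\max\{\ell(C),\ell(C')\}}.
\]
Pair the remaining rates of the two trees arbitrarily, and call such a transition a failure. The failure rate is at most
\begin{equation}\label{fail}
\sum_{g\in\tau(T)}\ell(g)\left(\frac{\ell(C\cap K)}{\ell(C)}+\frac{\ell(C'\cap K)}{\ell(C')}\right).
\end{equation}

A joint swap leads to the triple $(T-g+h,e,e')$. Neither $g$ nor $h$ has an endpoint in $S(T,e)$, so this set and $K$ are unchanged. The reverse joint swap has the same sets $C$ and $C'$, and hence the same rate. Thus the process of triples, killed at failure, is symmetric with respect to $J$. When it is started from $J$, its distribution at any later time is at most $J$. The $J$-measure of failure by time $u$ is therefore at most $u$ times the integral of \eqref{fail} against $J$.

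The two terms of \eqref{fail} have the same integral, because $J(T,e,e')=J(T',e',e)$. After summing over $e'$, the integral of the first term is
\[
\sum_T\pi(T)\sum_{g\in\tau(T)}\ell(g)\sum_{h\in C(T,g)}\frac{\ell(h)}{\ell(C(T,g))}\sum_{\substack{e\in T\setminus\tau(T)\\ h\in C(T,e)}}\ell(e).
\]
Every $e$ in the innermost sum lies on the path from an endpoint of $h$ to $\tau(T)$, so that sum is at most $2H(T)$. Hence failure by time $u$ has $J$-measure at most $4u\,\pi(LH)$. Until failure, the two trees have the same subtree $\tau$.

Now run the swap chain on $[0,s]$ and the truncated chain on $[s,t]$. Let $b(s)$ be the probability of a given event concerning the path of $\tau$ on $[0,t]$. The derivative $b'(s)$ is the sum, over minor swaps at time $s$, of the rate of the swap times the resulting change in conditional probability. The state at time $s$ has law $\pi$, and the inserted swap changes neither $\tau$ nor its past. The coupling therefore gives $|b'(s)|\le4(t-s)\pi(LH)$. Integrate over $s\in[0,t]$.
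\end{proof}

We return to the plane. Write $X^\delta$ for the stationary swap chain and $X^{\delta,k}$ for its truncation with $Z=Z_k$. By Lemma~\ref{L:twigs},
\begin{equation}\label{TV}
d_{\mathrm{TV}}\Big((\tau_k(X^\delta_s))_{s\le t},\,(\tau_k(X^{\delta,k}_s))_{s\le t}\Big)\le Ct^2\,2^{-0.16k}.
\end{equation}

\section{A symmetric measure on $\TT\times\TT$}\label{S:measure}

Let $T$ have law $\bP$, and let $\lambda^*$ be the length measure on $\bigcup_j\tau_j^*$. This is a measure on $D$ without atoms, and it is a function of $T$.

\begin{lemma}\label{L:two}
Almost surely, $\lambda^*$-almost every point has at most two preimages in $T$, and these are leaves.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:known}(ii), almost every point lies outside the image of $\bigcup_k\tau_k$, so its preimages are leaves. We show that only countably many points outside this image have three preimages.

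Let $z$ have preimages $x_1,x_2,x_3$ with median $o$. Assign to $z$ points $y_i\in\,]o,x_i[$, taken from a fixed countable set that is dense in every segment. The triple $(y_1,y_2,y_3)$ determines $o$. Suppose that $z'\ne z$, with preimages $x'_1,x'_2,x'_3$, is assigned the same triple. Let $b_i$ be the point at which $[o,x_i]$ and $[o,x_i']$ separate. The images of the nine segments $[b_i,o]$, $[b_i,x_i]$, $[b_i,x_i']$ then form a copy of $K_{3,3}$ in the sphere $\hat D$, which is impossible.
\end{proof}

\begin{definition}
The \emph{gluing measure} $\mu$ on $T\times T$ is the integral of $\delta_{(x,y)}+\delta_{(y,x)}$ with respect to $\lambda^*(dz)$, where $x\neq y$ are the two preimages of $z$. For $g$ in the skeleton, put $S_g:=\{x:g\in[\rho,x[\,\}$, and let $\mu_g$ be the restriction of $\mu$ to $S_g\times(T\setminus S_g)$. For $(x,y)$ in this set with $\phi(x)=\phi(y)$, let $T^{g,x,y}$ be the spatial tree formed from the completion of $S_g$ and from $T\setminus S_g$ by identifying $x$ with $y$. Define a measure $\bJ$ on $\TT\times\TT$ by
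\[
\int\Phi\,d\bJ:=\int\bP(dT)\int\lambda_T(dg)\int\frac{\mu_g(dx,dy)}{|\mu_g|}\,\Phi(T,T^{g,x,y}),
\]
where $|\mu_g|$ is the total mass. Define $\bJ_k$ in the same way, with $g$ restricted to $\tau_k$.
\end{definition}

Part (i) of the next result shows that this definition makes sense. Take $k$ large enough that $Z_k$ is not empty. Let $q_k$ be the probability kernel on $\TT$ with $\bJ_k(dT,dT')=\bP(dT)L_k(T)q_k(T,dT')$. Let $q_k^\delta$ be the kernel of one step of the truncated chain, including the steps with $h=g$.

\begin{proposition}\label{P:onestep}
\begin{itemize}
\item[(i)] Almost surely, $\lambda^*$-almost every point has exactly two preimages, and $0<|\mu_g|<\infty$ for $\lambda_T$-almost every $g$.
\item[(ii)] For each bounded continuous $\Phi$ on $\TT$, the pair $(T^\delta,q_k^\delta\Phi(T^\delta))$ converges in law to $(T,q_k\Phi(T))$.
\end{itemize}
\end{proposition}

\begin{proof}
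Pass to a subsequence and use Skorokhod's representation. We may then assume that $T^\delta$ and all the $\tau_j^*$ converge almost surely. We may assume the same of the maxima in Lemma~\ref{L:dual}(ii), for a sequence of compact sets exhausting $D$, and of the largest dual diameters in Proposition~\ref{P:known}(ii). The limits of these last quantities decrease to $0$ as $j\to\infty$. Fix a realization. Embed the trees isometrically in one compact metric space, in such a way that they converge together with their roots and their maps $\phi$.

For each $h\in\tau_j^*$, put mass $\ell(h)$ on each of the two ordered pairs of endpoints of $h$. This defines a measure $\mu_j^\delta$ on $T^\delta\times T^\delta$. Any limit point is symmetric, is carried by $\{\phi(x)=\phi(y)\}$, and has image $2\lambda^*|_{\tau_j^*}$ in the plane. It does not charge the diagonal. Indeed, the cycle that $h$ closes in $T^\delta$ separates two points of $Z_j$. It can therefore be small only if $h$ is close to $Z_j$ or to $\partial D$, and these sets are $\lambda^*$-null. By Lemma~\ref{L:two}, almost every point of $\tau_j^*$ has exactly two preimages, and the limit point is the part $\mu_j$ of $\mu$ that lies over $\tau_j^*$. So $\mu_j^\delta\to\mu_j$.

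Choose $g^\delta\in\tau_k(T^\delta)$ and $g\in\tau_k(T)$ according to length, coupled so that $g^\delta\to g$. Almost surely $g$ is neither the root, a leaf nor a branch point. Hence, if $x^\delta\to x\neq g$, then eventually $x^\delta\in S(T^\delta,g^\delta)$ if and only if $x\in S_g$. The marginals of $\mu_j$ are carried by leaves. So the restrictions of $\mu_j^\delta$ to pairs leading out of $S(T^\delta,g^\delta)$ converge to the restriction of $\mu_j$ to $S_g\times(T\setminus S_g)$.

By Lemma~\ref{L:dual}(ii), the rest of $C(T^\delta,g^\delta)$ has negligible length as $j\to\infty$. Therefore $\mu_g$ is finite, and it is the weak limit of the measures that put mass $\ell(h)$ on the inner and outer endpoints of each $h\in C(T^\delta,g^\delta)$. This dual cycle passes through $g^\delta$ and surrounds a point of $Z_k$, so its diameter is bounded below. For large $j$, the same holds for its part in $\tau_j^*$. The length of that part is then bounded below, because $\tau_j^*$ converges in its parametrization by length. Thus $|\mu_g|>0$, and (i) is proved.

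We can now couple the new edges so that their endpoints converge to a pair $(x,y)$ with law $\mu_g/|\mu_g|$. Each of the two pieces of $T^\delta-g^\delta$ converges together with its marked endpoint. So the new tree converges to $T^{g,x,y}$, which gives (ii).
\end{proof}

\begin{corollary}\label{C:truncated}
The measures $\bJ_k$ and $\bJ$ are symmetric. The chain $X^{\delta,k}$ converges in law in Skorokhod space to the stationary jump process $X^{(k)}$ that has marginal law $\bP$, jump rate $L_k$ and jump kernel $q_k$. The convergence is joint with that of the subtrees $\tau_j$ along the path.
\end{corollary}

\begin{proof}
The variables $L_k(T^\delta)$ are uniformly integrable. So $\bJ_k$ is the weak limit of the symmetric jump measures of the chains $X^{\delta,k}$. Also $\bJ_k\uparrow\bJ$.

Bias the initial laws by $L_k$, which makes the embedded jump chains stationary. For uniformly bounded measurable functions, write $\Phi_\delta\rightsquigarrow\Phi$ if $(T^\delta,\Phi_\delta(T^\delta))$ converges in law to $(T,\Phi(T))$. We claim that this implies $q_k^\delta\Phi_\delta\rightsquigarrow q_k\Phi$. Choose a bounded continuous $\tilde\Phi$ within $\eps$ of $\Phi$ in $L^1$ of the biased law. Then $\Phi_\delta$ is eventually within $2\eps$ of $\tilde\Phi$ in the corresponding discrete norm. The kernels are contractions in these norms, so the claim follows from Proposition~\ref{P:onestep}(ii).

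By induction, the finite-dimensional distributions of the jump chains converge. Each state of the limit chain has a law absolutely continuous with respect to $\bP$, so the subtrees $\tau_j$ and the holding rates converge as well. Since $L_k>0$, the bias can be removed. The limit process does not explode, since it makes on average $t\,\bP(L_k)<\infty$ jumps by time $t$.
\end{proof}

\section{A Dirichlet form and the limit process}\label{S:form}

\begin{definition}
For $f\in L^2(\TT,\bP)$, put
\[
\cE(f):=\frac12\int\big(f(T')-f(T)\big)^2\,\bJ(dT,dT').
\]
The domain of $\cE$ consists of all $f$ for which this is finite. Define $\cE_k$ in the same way from $\bJ_k$.
\end{definition}

The form $\cE_k$ is closed by Fatou's lemma. Since $\bJ_k$ is finite, the bounded functions form a core for it, and it is the Dirichlet form of $X^{(k)}$. The forms $\cE_k$ increase to $\cE$. A bounded function of $\tau_j$ is changed only by cuts in $\tau_j$, so it has finite energy, and $\cE$ is densely defined. By the monotone convergence theorem for closed forms \cite{Si}, $\cE$ is closed, and the semigroups of the $\cE_k$ converge strongly to its semigroup $(P_t)$. In particular, $\cE$ is a Dirichlet form.

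\begin{lemma}\label{L:uniform}
The probability that $\max\{H_k,\Delta_k\}$ exceeds $2^{-k/2}$ at some time in $[0,t]$ along the path of $X^\delta$ is at most $C(1+t)2^{-k}$.
\end{lemma}

\begin{proof}
Let $A$ be the set of trees with $\max\{H_k,\Delta_k\}>2^{-k/2}$. For a tree in $A$, choose a path to $\tau_k$ that witnesses this inequality. The chain can leave $A$ only by deleting an edge of this path or of $\tau_k$. So it leaves at rate at most $H_k+L_k$. In equilibrium, entrances and exits occur at the same mean rate. The probability in question is therefore at most
\[
\PP\{T^\delta\in A\}+t\,\EE[H_k+L_k;\,T^\delta\in A].
\]
On $A$ we have $W>2^{0.4k}$, and Lemma~\ref{L:twigs} completes the proof.
\end{proof}

\begin{theorem}\label{T:limit}
\begin{itemize}
\item[(i)] As $\delta\to0$, the stationary swap chain $X^\delta$ converges in law in the Skorokhod space $D([0,\infty),\TT)$ to a process $X$.
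\item[(ii)] The process $X$ is a stationary reversible Markov process with marginal law $\bP$ and Dirichlet form $\cE$.
\item[(iii)] Let $\theta$ be a conformal map of $D$ onto another domain bounded by an analytic Jordan curve. Replacing $\phi$ by $\theta\circ\phi$ turns $X$ into the limit process for $\theta(D)$ and the function $\tilde a$ given by $\tilde a\circ\theta=a\,|\theta'|^{-5/4}$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $j$. For $k\ge j$, the subtree $\tau_j$ is a function of $\tau_k$. So \eqref{TV} and Corollary~\ref{C:truncated} show that the processes $\tau_j(X^\delta)$ are tight along any sequence $\delta\to0$.

By Lemma~\ref{L:uniform}, with high probability $X^\delta$ stays within $C2^{-j/2}$ of $\tau_j(X^\delta)$ on $[0,t]$, simultaneously for all large $j$. Hence $X^\delta$ satisfies the modulus condition for tightness. It also satisfies compact containment. To see this, consider trees that, for each large $j$, have $\tau_j$ in a prescribed compact set and $\max\{H_j,\Delta_j\}\le2^{-j/2}$. Such trees are uniformly totally bounded. Their maps $\phi$ are equicontinuous, because projection onto $\tau_j$ does not increase distances and moves images by at most $\Delta_j$. They therefore form a relatively compact subset of $\TT$. Thus $X^\delta$ is tight.

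Let $\Phi_1,\dots,\Phi_n$ be bounded Lipschitz functions on $\TT$. Replace each tree by its subtree $\tau_k$, and use Lemma~\ref{L:twigs} and \eqref{TV}. This shows that
\[
\EE\prod_i\Phi_i(X^\delta_{t_i})-\EE\prod_i\Phi_i(X^{\delta,k}_{t_i})\longrightarrow0\qquad(k\to\infty),
\]
uniformly in $\delta$. As $\delta\to0$, the second expectation converges to the one for $X^{(k)}$. As $k\to\infty$, the latter converges to the corresponding expression in $(P_t)$, by strong convergence of the semigroups. This identifies every limit point, and proves (i) and (ii).

For (iii), the unparametrized tree is conformally invariant in law, and the construction of the dual tree commutes with $\theta$. Under $\theta$, Minkowski content is multiplied locally by $|\theta'|^{5/4}$ \cite{LR}. The choice of $\tilde a$ therefore preserves both the metric $d$ and the gluing measure. So $\bP$ and $\bJ$ are carried to their counterparts in $\theta(D)$, and these determine the law of the process.
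\end{proof}

\section{Random walk among the pieces of a cut tree}\label{S:walk}

Let $F$ be the forest obtained from $T^\delta$ by deleting each edge independently with probability $p$. Given $F$, the tree $T^\delta$ is uniform among the spanning trees that contain $F$. Throughout this section, $\delta\to0$ along a sequence and
\begin{equation}\label{regime}
p\to0,\qquad p\,\delta^{-5/4}\to\infty.
\end{equation}

\begin{definition}
For $B\subset E$, the \emph{network of $B$} has a large conductance $M_\delta$ on $B$ and conductance $1$ on the other edges. Write $G_B$ for the inverse of its Laplacian with zero boundary values. Write $\cQ$ for the Dirichlet energy of the network of $F$, and $Y$ for the random walk in that network, stopped on $\partial V$. Let $m$ be $\delta^2$ times counting measure on $V$.
\end{definition}

We take $M_\delta$ so large that, for each value of $F$, the weighted spanning tree of the network is within $\delta$ in total variation of the conditional law of $T^\delta$. We also require that $G_F(m,m)$ be within $p$ of its limit as $M_\delta\to\infty$. Then
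\begin{equation}\label{green}
\EE\,G_F(m,m)\le Cp.
\end{equation}
Indeed, let $n:=|V|$, and let $N(B)$ be the number of spanning trees containing $B$. By the matrix-tree theorem, the limit of $G_F(m,m)$ is $N(F)^{-1}\sum m(S)^2$. The sum is over the spanning forests with two components that contain $F$, and $S$ is the component without the root. Now
\[
\PP\{F=B\}=(1-p)^{|B|}p^{\,n-|B|}N(B)/N(\emptyset),
\]
and the sum of $(1-p)^{|B|}p^{\,n-|B|}$ over the subsets $B$ of a forest with $n-1$ edges is $p$. So the limit has mean $p\,G_\emptyset(m,m)=O(p)$.

We use two standard energy estimates. Suppose that $\psi=(u-\chi)_+$ vanishes on $\partial V$ and that $u$ is harmonic wherever $\psi>0$. Then $\cQ(\psi)\le\cQ(u-\chi,\psi)=-\cQ(\chi,\psi)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sub}
\cQ(\psi)\le\text{the energy of $\chi$ on the edges that meet $\{\psi>0\}$}.
\end{equation}
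Next, suppose that $\chi\ge0$, and that $\chi\ge1$ on a set $A\subset V$. Apply \eqref{sub} with $u$ the hitting probability of $A$, and use $\langle m,\psi\rangle^2\le G_F(m,m)\cQ(\psi)$. This gives
\begin{equation}\label{hit}
\PP_m^F\{Y\text{ hits }A\}\le\langle m,\chi\rangle+\big(G_F(m,m)\,\cQ(\chi)\big)^{1/2},
\end{equation}
where $\PP^F_m$ denotes the walk started from the measure $m$, given $F$.

The next lemma supplies test functions that are constant along the edges of $F$.

\begin{lemma}\label{L:metric}
There are numbers $s\to0$ and functions $w:E\to[0,\infty)$, determined by $F$ and vanishing on $F$, with the following properties.
\begin{itemize}
\item[(i)] For each square $Q$ of side at least $s$, the sum of $w(e)^2$ over the edges meeting $Q$ is at most $C\operatorname{area}(Q)/p$.
\item[(ii)] For each $\eta>0$, with probability tending to $1$, every lattice path in $E$ of diameter at least $\eta$ has $w$-length at least its diameter.
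\end{itemize}
\end{lemma}

\begin{proof}
Put $s:=\delta\lceil(\lambda/p)^{4/5}\rceil$, with a constant $\lambda$ to be chosen. By \eqref{regime}, $s\to0$ and $\delta/s\to0$. Partition the plane into square blocks of side $s$, and write $jU$ for the concentric enlargement of a block $U$ by the factor $j$. Call $U$ \emph{good} if there is a function $\chi_U$ on $\delta\Z^2$ that equals $1$ on $U$, vanishes outside $3U$, is constant along the edges of $F$, and satisfies $\sum_e|\nabla\chi_U(e)|^2\le\Lambda/p$. Being bad is an increasing event that depends only on the edges of $F$ in $5U$.

We first show that, given $\eps_0>0$, we can choose $\lambda$ and $\Lambda$ so that eventually each block is bad with probability at most $\eps_0$. By monotonicity we may replace $T^\delta$ by $\cU$. Rescale so that $U$ has side $1$. The mesh is now $\delta':=\delta/s$, and $p$ is asymptotic to $\lambda\delta'^{5/4}$. By Lemma~\ref{L:dual}(i), we may further replace $\cU$ on $5U$ by the wired tree of a large fixed disc, with a small error in probability. We apply Section~\ref{S:trees} to this disc.

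Choose $k$ so that $\Delta_k\le1/10$ with high probability. Any path of the tree that crosses from $U$ to the complement of $3U$ then contains a path of $\tau_k$ in $3U$ of diameter at least $1/2$. Since $\tau_k$ converges in its parametrization by length, there are constants $N$ and $c$, independent of $\lambda$, for which the following holds with high probability. There are at most $N$ segments of $\tau_k$ in $3U$, each with at least $c\delta'^{-5/4}$ edges, such that every crossing path contains one of them.

For large $\lambda$, each segment contains a deleted edge $g_i$ with high probability. Let $\chi_U$ be the indicator of the set of vertices joined to $U$ in the tree with the $g_i$ removed. This set lies in $3U$, and its edge boundary is contained in $\bigcup_iC(T,g_i)$. By Lemma~\ref{L:dual}(ii), with high probability the boundary has at most $C\delta'^{-5/4}$ edges. This is at most $\Lambda/p$ for large $\Lambda$, as required.

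Now put $w:=4s\sum_{U\text{ good}}|\nabla\chi_U|$. Then (i) is immediate. For (ii) we use a Peierls argument. By Proposition~\ref{P:known}(iv), $j$ blocks whose enlargements $5U$ are disjoint are all bad with probability at most $\eps_0^j$. Hence a given set of $j$ blocks is at least half bad with probability at most $2^j\eps_0^{j/50}$. At most $Cs^{-2}C_0^j$ connected sets of $j$ blocks meet $D$, where $C_0$ is an absolute constant. Choose $\eps_0$ with $2C_0\eps_0^{1/50}\le1/2$. With probability tending to $1$, every such set with $j\ge\eta/(2s)$ is then at least half good.

A path of diameter $r\ge\eta$ visits a connected set of $j\ge r/(2s)$ blocks. For each good block $U$ that it visits, it also visits the complement of $3U$, and so it collects $w$-length at least $4s$ from $\chi_U$. Its total $w$-length is at least $2sj\ge r$.
\end{proof}

Write $d_w$ for the shortest path distance defined by $w$.

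\begin{corollary}\label{C:polar}
The quantity $\max_{v\in V}\PP^F_m\{Y\text{ hits }v\}$ tends to $0$ in probability.
\end{corollary}

\begin{proof}
Fix $\eta>0$ and $N\geq 1$, and work on the event in Lemma~\ref{L:metric}(ii). For $r\ge\eta$, let $B_r$ be the set of vertices within distance $r$ of $v$. The function $(1-d_w(\cdot,B_r)/r)_+$ equals $1$ on $B_r$, vanishes outside $B_{2r}$, and has energy at most $C/p$. For $r=4\eta,4^2\eta,\dots,4^N\eta$, the gradients of these functions have disjoint supports. Their average $\chi$ therefore has $\cQ(\chi)\le C/(Np)$. Also $\chi(v)=1$ and $\langle m,\chi\rangle\le C(4^N\eta)^2$. These bounds do not depend on $v$. Apply \eqref{hit} and \eqref{green}, and let $\eta\to0$ and then $N\to\infty$.
\end{proof}

Fix a non-constant real harmonic polynomial $\xi$. Let $u_B$ be the function that is harmonic on $V$ for the network of $B$ and equals $\xi$ on $\partial V$. For a spanning tree $T$, let $\xi_T(v)$ be the value of $\xi$ at the boundary vertex where the branch of $v$ ends. By Wilson's algorithm,
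\begin{equation}\label{wilson}
u_F(v)=\EE[\xi_{T^\delta}(v)\mid F]+O(\delta).
\end{equation}

The next proof uses determinantal measures. A subspace $\mathcal H$ of $\R^E$ of dimension $n$ defines a probability measure on the $n$-element subsets $B$ of $E$. The mass of $B$ is proportional to the squared determinant of the restriction of a basis of $\mathcal H$ to $B$. Lyons \cite[Theorem 6.2]{Ly} proved that if $\mathcal H_1\subset\mathcal H_2$, then the two random sets can be coupled so that the first is contained in the second.

\begin{proposition}\label{P:concentration}
Let $Q\subset D$ be a closed square, and let $\nu$ be the uniform distribution on its vertices. Then $\langle\nu,u_F-\xi\rangle\to0$ in probability.
\end{proposition}

\begin{proof}
The mean of $\langle\nu,u_F\rangle$ is $\langle\nu,u_\emptyset\rangle+O(\delta)$, and $u_\emptyset-\xi\to0$ uniformly. So it suffices to show that the variance tends to $0$.

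Consider the functions on $V\cup\partial V$ whose boundary values are $t\xi$ for some $t\in\R$. Use their values $\psi$ on $V$, together with $t$, as coordinates. Their gradients form a subspace $\mathcal H'\subset\R^E$ of dimension $n+1$. The hyperplane $\{t=0\}$ defines the uniform spanning tree. For $\sigma=\pm1$, let $B_\sigma$ be the random set defined by the hyperplane $\{\langle\nu,\psi\rangle=\sigma t\}$. By Lyons' theorem, each of $T^\delta$ and $B_\sigma$ can be obtained by removing one edge from the random set defined by $\mathcal H'$. Hence they can be coupled so that
\begin{equation}\label{twoedges}
|T^\delta\,\triangle\,B_\sigma|\le2.
\end{equation}

We have $\PP\{B_\sigma=B\}=\omega_\sigma(B)/\Omega_\sigma$, where $\Omega_\sigma$ is a normalizing constant and $\omega_\sigma(B)$ is the squared determinant of the following $n+1$ linear forms in $(\psi,t)$: the gradients along the edges of $B$, and $\langle\nu,\psi\rangle-\sigma t$. The cofactor of the entry $-\sigma$ vanishes unless $B$ is a spanning tree. For a spanning tree, the determinant is $\pm(\langle\nu,\xi_B\rangle-\sigma)$. Thus
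\begin{equation}\label{polarize}
\omega_{-1}(B)-\omega_{1}(B)=4\,\langle\nu,\xi_B\rangle\,\mathbf 1\{B\text{ is a spanning tree}\}.
\end{equation}

To compute $\Omega_\sigma$, write each function as $tu_\emptyset$ plus a function that vanishes on $\partial V$. The two summands have orthogonal gradients, and the Cauchy--Binet formula gives
\[
\frac{\Omega_\sigma}{N(\emptyset)}=G_\emptyset(\nu,\nu)\sum_{e\in E}|\nabla u_\emptyset(e)|^2+\big(\langle\nu,u_\emptyset\rangle-\sigma\big)^2\le C.
\]
Let $\Psi$ be any function of sets of edges. Summing \eqref{polarize} against $\Psi-\EE\Psi(T^\delta)$ yields
\begin{equation}\label{cov}
\big|\Cov\big(\langle\nu,\xi_{T^\delta}\rangle,\Psi(T^\delta)\big)\big|\le C\max_{\sigma}\big|\EE\Psi(B_\sigma)-\EE\Psi(T^\delta)\big|.
\end{equation}

Take $\Psi(B):=\EE\langle\nu,u_{B'}\rangle$, where $B'$ is obtained from $B$ by deleting each edge with probability $p$. By \eqref{wilson}, the covariance in \eqref{cov} is $\Var\langle\nu,u_F\rangle+O(\delta)$. On the right side, use the coupling \eqref{twoedges} and the same deletions for both sets. The two networks then differ in at most two edges, and their random walks agree until they hit an endpoint of one of these edges. Since $\nu\le Cm$, the right side is at most $C\,\EE\max_v\PP_m^F\{Y\text{ hits }v\}$. This tends to $0$ by Corollary~\ref{C:polar}.
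\end{proof}

\begin{proposition}\label{P:invariance}
Let $y$ be uniform in $D$ and independent of $F$, and start $Y$ from $y$. The conditional law of $Y$ given $(F,y)$ converges in probability to the law of Brownian motion started from $y$ and stopped on $\partial D$. Here curves are compared in the uniform metric modulo reparametrization.
\end{proposition}

\begin{proof}
We first show that, for every harmonic polynomial $\xi$,
\begin{equation}\label{along}
\sup_i|u_F(Y_i)-\xi(Y_i)|\to0\quad\text{in probability}.
\end{equation}
Fix $\eta>0$, and cover $\overline D$ by a grid of squares of side $\eps$. Call a square \emph{exceptional} if it meets $\partial D$ or contains a vertex where $|u_F-\xi|>\eta$.

By \eqref{wilson}, the mean oscillation of $u_F$ on a square is at most $O(\delta)$ plus a constant times the probability that two of its vertices have branches ending at different boundary vertices. For the square containing a fixed point of $D$, this probability tends to $0$ as $\delta\to0$ and then $\eps\to0$, by Proposition~\ref{P:known}(ii). Proposition~\ref{P:concentration} and dominated convergence now show that the total area $A$ of the exceptional squares tends to $0$ in mean in the same limit.

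Let $b$ be a Lipschitz constant for $\xi$ on a disc containing $\overline D$, and put
\[
\tilde\xi(v):=\min_x\{\xi(x)+b\,d_w(x,v)\}.
\]
Then $|\nabla\tilde\xi|\le bw$. By Lemma~\ref{L:metric}(ii), $\xi-\eta\le\tilde\xi\le\xi$ with probability tending to $1$. On this event, the function $\psi:=(u_F-\tilde\xi-2\eta)_+$ vanishes on $\partial V$ and outside the exceptional squares. It is at least $\eta$ wherever $u_F-\xi\ge3\eta$. By \eqref{sub} and Lemma~\ref{L:metric}(i), $\cQ(\psi)\le CA/p$. Now \eqref{hit} with $\chi=\psi/\eta$, together with \eqref{green}, shows that $Y$ visits $\{u_F-\xi\ge3\eta\}$ with probability tending to $0$. The same argument for $-\xi$ gives \eqref{along}.

Given $F$, the process $u_F(Y_i)$ is a bounded martingale. So for any stopping times $\sigma\le\sigma'$, the conditional expectation of $\xi(Y_{\sigma'})-\xi(Y_\sigma)$ given the past at $\sigma$ tends to $0$ in $L^1$. Apply this to the successive exit times from discs of radius $\eps$ centred at the current position, continuing until the position is within $2\eps$ of $\partial D$. The uniform distribution is the only law on a circle that gives every harmonic polynomial its value at the centre. So the successive exit positions converge to those of Brownian motion. Between these times, both curves move by $O(\eps)$.

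It remains to treat the final piece of the walk. Harmonic polynomials are dense in $C(\partial D)$. So the conditional law of the endpoint of this piece is close to harmonic measure from its starting point, and that measure is concentrated near the starting point when $\eps$ is small. Apply Doob's inequality to the martingales in \eqref{along} for the two coordinate functions. It shows that the whole final piece is small with high probability. Let $\eps\to0$.
\end{proof}

\section{Loss of memory}\label{S:mixing}

We now show that $F$ carries no macroscopic information about the tree. Assume \eqref{regime} for the moment. At a cost of $\delta$ in total variation, we may suppose that, given $F$, the tree $T^\delta$ is exactly the weighted spanning tree of the network of $F$.

Let $z_1,\dots,z_k,y,z$ be independent uniform points of $D$, independent of everything else. Let $\tau$ be the subtree spanned by $z_1,\dots,z_k$ and the root. For $v\in\{y,z\}$, let $\alpha^v$ be the part of the branch of $v$ outside $\tau$, parametrized by length from $\tau$ towards $v$. Write $\alpha^v_t$ for this path stopped at length $t$, or on the lattice at the next vertex.

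Given $\tau$ and a lattice path $\beta$ growing from it, let $\kappa(v)$ be the probability that $Y$, started from $v$, first meets $\tau\cup\beta\cup\partial V$ at the tip of $\beta$. In the continuum, let $K(\beta)$ be the ratio of the Poisson kernels of $D\setminus(\tau\cup\beta)$ at the tip, seen from $y$ and from $z$.

\begin{lemma}\label{L:poisson}
Fix $t>0$, and take $\beta=\alpha_t^z$ on the lattice and in the limit. Consider a coupling in which the points are the same for all $\delta$, the trees converge almost surely, and the conditional laws of the walks from $y$ and $z$ converge almost surely to Brownian laws. Then, almost surely on the event that the limiting $\alpha^z$ is longer than $t$,
\[
\liminf_{\delta\to0}\kappa(y)/\kappa(z)\ge K(\beta).
\]
\end{lemma}

\begin{proof}
Remove from the plane the edges of $\tau\cup\beta$ and the lattice edges outside $E$. Let $D_\delta$ be the component that contains $z$. It is simply connected. Let $\theta_\delta$ map it conformally onto the unit disc, with $\theta_\delta(z)=0$ and positive derivative there. Define $\theta$ in the same way for the limit domain $D\setminus(\tau\cup\beta)$.

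The boundaries converge to an embedded finite graph with the same incidences, so they are uniformly locally connected. Hence $\theta_\delta^{-1}\to\theta^{-1}$ uniformly on the closed disc \cite[Corollary 2.4]{Po}. The tip of $\beta$ is a single prime end. Its image under $\theta_\delta$ therefore converges to its image $\zeta$ under $\theta$.

For the walk from $v\in\{y,z\}$, the image under $\theta_\delta$ of its exit point from $D_\delta$ converges in law to harmonic measure from $\theta(v)$. To see this, couple the walk to be uniformly close to a Brownian motion, and stop the latter at distance $\eps$ from the boundary of the limit domain. Before moving a further distance $\sqrt\eps$, with high probability the Brownian motion either reaches $\partial D$ or closes a loop around the nearest boundary point, in a manner that persists under small perturbations. The walk must exit $D_\delta$ by the corresponding time. Its last piece thus has diameter $O(\sqrt\eps)$. By Beurling's estimate, the image of that piece under $\theta_\delta$ is small, uniformly in $\delta$.

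Let $P$ be the Poisson kernel of the disc seen from $\theta(y)$, normalized so that $P(\zeta)=K(\beta)$. Since $y$ is independent of $(\tau,\beta,z)$, almost surely $\zeta$ is not the minimum point of $P$. Take $c$ with $\min P<c<P(\zeta)$. Choose three disjoint closed arcs that do not contain $\zeta$: arcs $I_1$ and $I_2$ close to $\zeta$ and on opposite sides of it, on which $P>c$, and an arc $I_3$ on which $P<c$.

Let $G$ be the Green function of the network in $D_\delta$, and put $\psi:=G(\cdot,y)-cG(\cdot,z)$. Consider an edge leading from a vertex $x$ out of $D_\delta$. The probability of exiting through it from $y$, minus $c$ times the probability from $z$, has the sign of $\psi(x)$. So for small $\delta$ there are exit edges with $\psi>0$ in $I_1$ and in $I_2$, and one with $\psi<0$ in $I_3$.

Suppose that $\kappa(y)<c\kappa(z)$. Then there is also an exit edge with $\psi<0$ at the tip. The signs of these four edges alternate around the boundary. By the maximum principle, every vertex with $\psi>0$ is joined to $y$ within $\{\psi>0\}$, and every vertex with $\psi<0$ is joined to $z$ within $\{\psi<0\}$. We obtain two disjoint crosscuts of $D_\delta$ with interlaced endpoints, which is impossible. Thus $\kappa(y)\ge c\kappa(z)$ for small $\delta$. Let $c\uparrow K(\beta)$.
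\end{proof}

\begin{proposition}\label{P:forest}
Let $\Phi$ be a bounded continuous function on $\TT$. If $p\delta^{-5/4}\to\infty$, then $\Var\EE[\Phi(T^\delta)\mid F]\to0$.
\end{proposition}

\begin{proof}
Increasing $p$ amounts to further independent deletions, which decrease the variance. So we may assume \eqref{regime}. It suffices to show that $\Cov(f_\delta,\Phi(T^\delta))\to0$ whenever $f_\delta$ is a function of $F$ with values in $[0,1]$. Pass to a subsequence along which $(f_\delta,T^\delta)$ converges in law to some $(\tilde f,T)$, and put $f:=\EE[\tilde f\mid T]$. We must prove that $f$ is constant.

Conditioning a weighted spanning tree to contain a set of edges contracts those edges. Hence, by Wilson's algorithm, given $F$ and the points,
\[
\PP\{\text{the subtree is $\tau$, and $\alpha^v$ begins with $\beta$}\}=\PP\{\tau\cup\beta\subset T^\delta\}\,\kappa(v),
\]
for admissible $\tau$ and $\beta$ and $v\in\{y,z\}$ outside them. Let $\Psi\ge0$ be a bounded continuous function of the points, $\tau$ and a path, and suppose that it vanishes when the path comes within some fixed distance of $y$ or $z$. Then
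\[
\EE[f_\delta\,\Psi(\alpha_t^y)]\ge\EE\big[f_\delta\,\Psi(\alpha_t^z)\,\kappa(y)/\kappa(z)\big].
\]
Proposition~\ref{P:invariance} and Skorokhod's representation provide the coupling required in Lemma~\ref{L:poisson}. By Fatou's lemma,
\[
\EE[f\,\Psi(\alpha_t^y)]\ge\EE[f\,\Psi(\alpha_t^z)K(\alpha_t^z)].
\]
Exchanging $y$ and $z$ replaces $K$ by $1/K$ and gives the opposite inequality between the two measures. So, as measures on paths that avoid $y$ and $z$,
\begin{equation}\label{RN}
\EE[f;\,\alpha_t^y\in d\beta]=K(\beta)\,\EE[f;\,\alpha_t^z\in d\beta].
\end{equation}
This holds conditionally on $\tau$ and the points, which we now fix. Write $\bar f$ for the conditional mean of $f$. It does not depend on $y$ or $z$.

Let $\sigma_R$ be the first time at which the hyperbolic distance between $y$ and $z$ in the slit domain reaches $R$, where $R$ exceeds the initial distance. This happens before the path reaches either point. Up to this time $K$ is continuous, and it is bounded by Harnack's inequality. Let $\sigma\le\sigma_R$ be a stopping time of the right-continuous filtration of the path. Approximate it from above by times with values in $2^{-j}\mathbb N$, and apply \eqref{RN} on the event that the approximation is less than $\sigma_{R+1}$. Summing over the values and letting $j\to\infty$ gives
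\begin{equation}\label{optional}
\EE[f\,K(\alpha_\sigma^z)]=\bar f.
\end{equation}

Now parametrize $\alpha^z$ by capacity. It is a radial $\mathrm{SLE}_2$, so its filtration is generated by its initial prime end and a driving Brownian motion $B$. Let $N_t$ be the conditional expectation of $f$ in this filtration. By martingale representation,
\[
N_t=N_0+\int_0^t\gamma_s\,dB_s,
\]
where $N_0$ and $\gamma$ do not depend on $y$. By \eqref{optional}, the product of $N$ with $K_t:=K(\alpha^z_t)$ is a martingale up to time $\sigma_R$. The same identity for the constant function $1$ shows that $K$ is a martingale. Hence $\langle N,K\rangle=0$ up to $\sigma_R$.

Let $y_t$ be the image of $y$ under the Loewner map, and $\zeta_t$ the driving point. Then $K_t=(1-|y_t|^2)/|\zeta_t-y_t|^2$. The coefficient of $dB_t$ in $dK_t$ is therefore non-zero unless $y_t/\zeta_t$ is real. For each $t$, the exceptional values of $y$ form a curve of zero area. By Fubini's theorem, $\gamma=0$ almost everywhere up to $\sigma_R$. Letting $R\to\infty$, we see that $N$ is constant in time.

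Thus the conditional expectation of $f$ given $\alpha^z$ is $N_0$, a bounded function of the initial prime end. By \eqref{optional} with $\sigma=0$, the Poisson integral of this function equals $\bar f$ at almost every $y$. So $N_0=\bar f$.

We have shown that adding the branch of one more uniform point does not change the conditional expectation of $f$. By induction, $f$ has constant conditional expectation given the subtree spanned by any finite number of independent uniform points. The preimages of an infinite sequence of such points are dense in $T$, because each point of $\bigcup_jZ_j$ has a unique preimage. So these subtrees determine $T$, and $f$ is constant.
\end{proof}

The condition on $p$ cannot be weakened. If $p\delta^{-5/4}$ stays bounded, then $F$ contains $\tau_k$ with probability bounded below. If it tends to $0$, this probability tends to $1$, and $\Phi(T^\delta)$ is asymptotically a function of $F$.

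The last ingredient is the theorem of Anari, Liu, Oveis Gharan and Vinzant \cite[Theorem 1.1]{ALOV} that the basis exchange walk on a matroid of rank $r$ has spectral gap at least $1/r$. For the uniform spanning tree of any finite connected graph, it says that
\begin{equation}\label{poincare}
\Var f(T)\le\frac12\,\EE\sum_{g\in T}\frac1{|C(T,g)|}\sum_{h\in C(T,g)}\big(f(T-g+h)-f(T)\big)^2.
\end{equation}

\begin{theorem}\label{T:mixing}
\begin{itemize}
\item[(i)] If $t_\delta\to t\in[0,\infty)$, then $(X_0^\delta,X^\delta_{t_\delta})$ converges in law to $(X_0,X_t)$. If $t_\delta\to\infty$, however slowly, then it converges in law to a pair of independent trees with law $\bP$.
\item[(ii)] The process $X$ is mixing: for every $f\in L^2(\TT,\bP)$, we have $P_tf\to\int f\,d\bP$ in $L^2$ as $t\to\infty$. If $f$ is not constant, then $\Cov(f(X_0),f(X_t))>0$ for every finite $t$.
\end{itemize}
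\end{theorem}

\begin{proof}
The case of finite $t$ follows from Theorem~\ref{T:limit}, since a stationary c\`adl\`ag process has no fixed discontinuities.

Suppose that $t_\delta\to\infty$. Let $\Phi$ and $\Psi$ be continuous functions on $\TT$ bounded by $1$, and put
\[
f(T):=\EE[\Psi(X^\delta_{t_\delta})\mid X_0^\delta=T].
\]
By the spectral theorem, the Dirichlet form of the swap chain satisfies $\cE^\delta(f)\le1/t_\delta$. Take $p:=\delta^{5/4}\min\{t_\delta^{1/2},\delta^{-1}\}$, and apply \eqref{poincare} to the graph with $F$ contracted. Contraction does not change the sets $C(T,g)$ for $g\notin F$, and each edge of $T^\delta$ lies outside $F$ with probability $p$. Since all lengths are comparable to $\delta^{5/4}$,
\[
\EE\Var(f(T^\delta)\mid F)\le Cp\,\delta^{-5/4}\,\cE^\delta(f)\le Ct_\delta^{-1/2}.
\]
Consequently,
\[
\big|\Cov(\Phi(X_0^\delta),\Psi(X^\delta_{t_\delta}))\big|\le Ct_\delta^{-1/4}+\big(\Var\EE[\Phi(T^\delta)\mid F]\big)^{1/2}.
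\]
This tends to $0$ by Proposition~\ref{P:forest}, which proves (i).

For bounded continuous $\Phi$, the covariance of $\Phi(X_0)$ and $\Phi(X_t)$ is $\|P_{t/2}\Phi-\int\Phi\,d\bP\|_2^2$. If this did not tend to $0$, then choosing $t_\delta\to\infty$ slowly enough would contradict (i). Such functions are dense in $L^2$, so $X$ is mixing. The last assertion holds because $P_{t/2}$ is injective, again by the spectral theorem.
\end{proof}

\end{document}
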